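\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\F{\mathbb{F}}
\newcommand\eps{\varepsilon}
\newcommand\NN{\mathcal{N}}
\newcommand\LL{\mathcal{L}}
\newcommand\Amp{\operatorname{Amp}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title[Universality of cubic wave and Schr\"odinger equations]{On the universality of the cubic wave and Schr\"odinger equations}
\author{Claude}
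\date{Autonomous unpublished manuscript}

\begin{abstract}
Tao showed that the wave equation $\partial_t^2u-\Delta u=-(\nabla V)(u)$ can contain a large class of finite-dimensional flows, and a universal Turing machine, if $u$ has many components and the potential $V$ is built for the purpose. We show that universality is already present in two fixed scalar equations on fixed flat domains: $\partial_t^2u-\Delta u+u+u^3=0$ on $\T^4$ or $\R\times\T^4$, and $i\partial_tu+\Delta u=|u|^2u$ on $\T^2$ or $\R\times\T^2$. The program is written entirely in the initial data, which may be arbitrarily small.

On the tori, the amplitudes of finitely many Fourier modes can be made to follow any smooth flow on any closed manifold, to any accuracy and for any finite duration. On the products with $\R$ they can follow any member of a $C^\infty$-dense class of flows for all time, with an error tending to zero. This class contains a flow which detects the halting of every Turing machine, so that both equations are Turing complete on these products. The main step is an exact algebraic statement: up to a phase and a change of time scale, \emph{every} phase-invariant quartic Hamiltonian system with rational coefficients is the restriction, to an invariant linear subspace, of the resonant system of the cubic Schr\"odinger equation on $\T^2$.
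\end{abstract}

\maketitle

\section{Introduction}

In this paper a \emph{smooth flow} $(N,Y)$ consists of a closed manifold $N$ and a smooth vector field $Y$ on it. The trajectory through $y\in N$ is denoted $y(\tau)\coloneqq e^{\tau Y}y$. We write $\T^d\coloneqq(\R/2\pi\Z)^d$ and $\langle k\rangle\coloneqq(1+|k|^2)^{1/2}$.

Tao \cite{tao-well} studied which flows occur inside the nonlinear wave equation
\begin{equation}\label{nlw}
\partial_t^2u-\Delta u=-(\nabla V)(u),\qquad u\colon\R\times\T^d\to\R^m.
\end{equation}
He proved that a flow without fixed points embeds in \eqref{nlw}, for some $m$ and some smooth $V\colon\R^m\to\R$, exactly when it carries a $1$-form $\theta$ with $\theta(Y)>0$ whose Lie derivative along $Y$ is exact. He deduced that $V$ can be chosen so that \eqref{nlw} simulates a universal Turing machine. In that construction the flow is written into the potential. The motivation, however, was the prospect of programming the initial data of an equation that is given in advance. It is therefore natural to ask whether a classical equation, with no adjustable ingredient, is universal.

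We study this question for the cubic Klein--Gordon equation
\begin{equation}\label{kg}
\partial_t^2u-\Delta u+u+u^3=0,
\end{equation}
which is \eqref{nlw} with $m=1$ and $V(u)=\frac12u^2+\frac14u^4$, and for the cubic Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u=|u|^2u.
\end{equation}
The spatial domain will be the torus $\T^d$ or the \emph{waveguide} $\R\times\T^d$, where
$$ d=4\ \text{ for \eqref{kg}},\qquad d=2\ \text{ for \eqref{nls}}.$$
Points of the waveguide are written $(x_0,x)$. The \emph{state} $u[t]$ of a solution is $(u(t),\partial_tu(t))$ for \eqref{kg} and $u(t)$ for \eqref{nls}. We measure it in the space $X^s$, which is $H^s\times H^{s-1}$ or $H^s$ respectively, for a fixed but arbitrary integer $s\ge4$.

We observe a solution through the sizes of its Fourier modes. For $k\in\Z^d$ let $\hat u(t,k)\coloneqq(2\pi)^{-d}\int_{\T^d}ue^{-ik\cdot x}\,dx$, where on the waveguide we integrate over the slice $x_0=0$. The \emph{amplitude} of the mode $k$ is
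$$ \Amp_k(t)\coloneqq\begin{cases}|\hat u(t,k)+i\langle k\rangle^{-1}\partial_t\hat u(t,k)|&\text{for \eqref{kg}},\\ |\hat u(t,k)|&\text{for \eqref{nls}}.\end{cases}$$
For the linear equations, $\Amp_k(t)$ is constant on the torus, and $t^{1/2}\Amp_k(t)$ converges on the waveguide when the data are Schwartz. Any dynamics seen in these quantities is thus due to the nonlinearity.

The flows that we can reproduce exactly are the following.

\begin{definition}[Polynomial flows]
A \emph{polynomial flow} in $\R^n$ is a smooth flow $(N,Y)$ in which $N$ is a submanifold of $(0,+\infty)^n$ lying on a sphere centred at the origin, and $Y$ is the restriction to $N$ of a polynomial map $\R^n\to\R^n$.
\end{definition}

Positivity of the coordinates is only a normalisation. If $N$ lies in a centred sphere and in $[-1,1]^n$, then the map
\begin{equation}\label{positive}
y\mapsto(2+y_1,\dots,2+y_n,2-y_1,\dots,2-y_n)
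\end{equation}
moves it to a centred sphere in the positive orthant. Here are some examples.
\begin{itemize}
\item Every trigonometric polynomial vector field on a torus gives a polynomial flow. This includes the example of Bryant, which was shown in \cite{tao-well} not to embed in \eqref{nlw} for any $V$.
\item Let $\Sigma(x)\coloneqq(2x,|x|^2-1)/(1+|x|^2)$ be the inverse stereographic projection from $\R^m$ to $S^m$. If $y=\Sigma(x)$, then $x_j=y_j/(1-y_{m+1})$, and the entries of the derivative of $\Sigma$ at $x$ are polynomials in $y$. Hence for any polynomial vector field $Z$ on $\R^m$ and any large integer $p$, the field
\begin{equation}\label{stereo}
(1-y_{m+1})^p\,\Sigma_*Z
\end{equation}
extends to a polynomial vector field tangent to $S^m$. So every polynomial ODE occurs within a polynomial flow after a change of time.
\end{itemize}
In fact this class is dense (compare \cite{torres}).

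\begin{proposition}[Polynomial flows are dense]\label{dense}
Every closed manifold $N$ has an embedding in some $\R^n$ for which the vector fields $Y$ making $(N,Y)$ a polynomial flow are $C^\infty$-dense among all smooth vector fields on $N$.
\end{proposition}

\begin{proof}
By the Nash--Tognoli theorem \cite[Chapter 14]{bcr}, $N$ is diffeomorphic to a nonsingular real algebraic subset of some $\R^m$, say of codimension $c$. Given a point of this set, choose $c$ polynomials vanishing on the set whose Jacobian matrix $J$ has rank $c$ at that point, and put $G\coloneqq JJ^T$. Consider the polynomial matrix $\det(G)I-J^T\operatorname{adj}(G)J$. At points of $N$ where $G$ is invertible, it is $\det G$ times the orthogonal projection to the tangent space, and at all other points of $N$ it vanishes. Its columns are therefore tangent to $N$. By compactness, finitely many such columns span every tangent space.

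Applying \eqref{stereo} and \eqref{positive}, we place $N$ on a sphere in the positive orthant, with polynomial tangent fields $Z_i$ that still span every tangent space. Any smooth vector field on $N$ can be written as $\sum_if_iZ_i$ with smooth $f_i$, and we approximate each $f_i$ by polynomials.
\end{proof}

Our main result is that both equations contain all polynomial flows.

\begin{theorem}[Universality]\label{main}
Consider either \eqref{kg} or \eqref{nls}, and let $(N,Y)$ be a polynomial flow in $\R^n$. Then there are frequencies $\ell_1,\dots,\ell_n\in\Z^d$ and constants $\mu,c,C,\eps_0>0$ such that the following statements hold for all $0<\eps\le\eps_0$.
\begin{itemize}
\item[(i)] (Torus) There is a smooth embedding $\Phi$, independent of $\eps$, of $N$ into a finite-dimensional space of trigonometric polynomial states on $\T^d$, with the following property. If $y\in N$ and $\|u[0]-\eps\Phi(y)\|_{X^s}\le\eps^3$, then the solution $u$ exists up to the time $t_\eps\coloneqq c\eps^{-2}\log(1/\eps)$, and
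$$ \bigl|\Amp_{\ell_j}(t)-\eps\,y_j(\mu\eps^2t)\bigr|\le C\eps^2\qquad(0\le t\le t_\eps,\ 1\le j\le n).$$
\item[(ii)] (Waveguide) There is a family $(u_y)_{y\in N}$ of solutions on $\R\times\T^d$, defined for all $t\ge1$ and with $\|u_y[t]\|_{X^s}\le C\eps$, such that $y\mapsto u_y[1]$ is a topological embedding of $N$ in $X^s$, and the amplitudes of $u_y$ obey
$$ \bigl|t^{1/2}\Amp_{\ell_j}(t)-\eps\,y_j(\mu\eps^2\log t)\bigr|\le C\eps t^{-1/4}\qquad(t\ge1,\ 1\le j\le n).$$
\end{itemize}
\end{theorem}

We prove this in Section \ref{proof-sec}, together with a variant of (i) for \eqref{kg} on the three-dimensional torus (Proposition \ref{three}). Note that the equation and the domain do not depend on the flow, or even on its dimension.

\begin{corollary}[All smooth flows]\label{all}
Let $(N,Y)$ be any smooth flow, with $N\subset\R^n$ embedded as in Proposition \ref{dense}, and let $\tau_0,\delta>0$. Then there are $\ell_1,\dots,\ell_n,\mu,\Phi$ such that, for all small $\eps$ and all $y\in N$, the solution on $\T^d$ with initial state $\eps\Phi(y)$ obeys
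$$ \bigl|\eps^{-1}\Amp_{\ell_j}(t)-y_j(\mu\eps^2t)\bigr|\le\delta\qquad(0\le\mu\eps^2t\le\tau_0,\ 1\le j\le n).$$
Moreover, Theorem \ref{main}(ii) applies to arbitrarily $C^\infty$-small perturbations of $Y$.
\end{corollary}

\begin{proof}
By Proposition \ref{dense} and Gronwall's inequality, there are polynomial flows on $N$, arbitrarily close to $Y$, whose trajectories stay within $\delta/2$ of those of $Y$ up to time $\tau_0$. Apply Theorem \ref{main} to them.
\end{proof}

Thus any behaviour that survives small perturbations of a flow, such as an Anosov flow or a hyperbolic strange attractor up to orbit equivalence, describes the asymptotics of some family of small solutions on the waveguide.

The mechanism behind Theorem \ref{main} is resonance. For a finitely supported function $a\colon\Z^d\to\C$, define
\begin{equation}\label{N-def}
\NN(a)_k\coloneqq\sum_{\substack{k_1-k_2+k_3=k\\(k_1-k_2)\cdot(k_3-k_2)=0}}a_{k_1}\overline{a_{k_2}}a_{k_3}.
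\end{equation}
The sum runs over the (possibly degenerate) rectangles with a vertex at $k$. The \emph{resonant system}
\begin{equation}\label{res}
i\partial_\tau a=\NN(a)
\end{equation}
governs the slow evolution of small solutions of \eqref{nls}. It does the same for \eqref{kg} when $a$ is supported on a sphere centred at the origin.

The system \eqref{res} has a quartic Hamiltonian which is invariant under phase rotation. It turns out that it contains essentially all systems of this kind. Call $H\colon\C^n\to\R$ a \emph{quartic Hamiltonian} if it is a homogeneous polynomial of degree four in $z,\bar z$ with $H(e^{i\theta}z)=H(z)$ for all real $\theta$. Call it \emph{rational} if its coefficients lie in $\mathbb Q(i)$. The associated equation of motion $i\partial_\tau z=\partial_{\bar z}H(z)$ conserves $|z|$.

\begin{theorem}[The resonant system is universal]\label{quartic}
Let $H$ be a rational quartic Hamiltonian on $\C^n$, and let $d\in\{2,4\}$. Then there are $\mu_0>0$ and a linear map $T$ from $\C^n$ to the functions supported on a finite subset of $\Z^d$, such that
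\begin{equation}\label{intertwine}
\NN(Tz)=2\|Tz\|_{\ell^2}^2\,Tz+\mu_0\,T\partial_{\bar z}H(z)\qquad(z\in\C^n).
\end{equation}
Each coordinate of $Tz$ that is not identically zero is a fixed unimodular multiple of one of the $z_j$, and each $z_j$ occurs the same positive number of times. If $d=4$, the finite set lies on a sphere centred at the origin.
\end{theorem}

In particular, if $z$ solves the equation of motion of $H$, then $\|Tz\|_{\ell^2}$ is constant and $e^{-2i\|Tz\|_{\ell^2}^2\tau}Tz(\mu_0\tau)$ is an exact solution of \eqref{res}. The dimension $d=2$ is the least possible, since for $d=1$ all rectangles are degenerate and \eqref{res} preserves every $|a_k|$.

We prove Theorem \ref{quartic} in Sections \ref{cube-sec} and \ref{program-sec}. Every coefficient in \eqref{N-def} equals one, so the difficulty is to find somewhere to store $H$. We choose a set of frequencies with the structure of a high-dimensional cube, in which the only rectangles are certain two-dimensional faces. The coefficients of $H$ are then stored in a pattern of signs on the vertices.

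Finally, Theorem \ref{main} gives Turing completeness in the sense of \cite{tao-well}. Fix an effective numbering of all pairs consisting of a Turing machine and a finite input. Let $\mathtt{HALT}\subset\mathbb N$ be the set of numbers of those pairs for which the machine halts.

\begin{theorem}[Turing completeness]\label{turing}
Consider either \eqref{kg} or \eqref{nls}. There are a polynomial flow $(N,Y)$, explicit points $y^m\in N$ with rational coordinates for $m\in\mathbb N$, a frequency $\ell\in\Z^d$, and constants $\eps_1,t_1>0$ such that, in the notation of Theorem \ref{main}, the following are equivalent.
\begin{itemize}
\item[(a)] $m\in\mathtt{HALT}$.
\item[(b)] For some $0<\eps\le\eps_1$, the solution on $\T^d$ with initial state $\eps\Phi(y^m)$ has $\Amp_\ell(t)>2\eps$ at some time $0\le t\le t_\eps$.
\item[(c)] The event in (b) occurs for all sufficiently small $\eps>0$.
\item[(d)] The solution $u_{y^m}$ on $\R\times\T^d$, with $\eps=\eps_1$, has $t^{1/2}\Amp_\ell(t)>2\eps_1$ at some time $t\ge t_1$.
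\end{itemize}
In particular, no algorithm decides (b), (c) or (d) from $m$.
\end{theorem}

This is proved in Section \ref{turing-sec}. The states $\Phi(y^m)$ are explicit trigonometric polynomials of bounded degree. The states $u_{y^m}[1]$ are obtained by iterating an explicit contraction.

\begin{remark}[Scope]
On the torus we control solutions for a long but finite time, and we do not know whether this restriction can be removed. The statement for all time is proved on the waveguide and for polynomial flows, and we do not know whether every smooth flow occurs there without perturbation. We make no stability claim for the family in Theorem \ref{main}(ii). There is no conflict with the obstruction in \cite{tao-well}: what we embed in \eqref{res} is the product of $(N,Y)$ with a rotating phase, and such a product always carries the required $1$-form.
\end{remark}

\begin{remark}[Earlier universality results]
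After \cite{tao-well}, Tao \cite{tao-euler} embedded every energy-conserving quadratic ODE in the Euler equations on a suitable Riemannian manifold. Torres de Lizaur \cite{torres} deduced that a dense set of flows embeds in this way, and Cardona, Miranda and Peralta-Salas \cite{cmp} deduced Turing completeness. Our passage from quartic Hamiltonians to polynomial flows to Turing machines follows the same outline, with Theorem \ref{quartic} in the role of Tao's embedding theorem. In those papers the manifold and its metric are adapted to the dynamics. Other works obtain computation from the paths of fluid particles, using an adapted metric \cite{cmpp,dgmp}, an adapted force \cite{openai}, or a Beltrami field on $\R^3$ \cite{beltrami}. Here the equation and the flat domain are fixed, there is no force, and the simulation takes place in the phase space of the equation.
\end{remark}

\begin{remark}[Earlier work on the resonant system]
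The idea of building a finite set of frequencies on which \eqref{res} collapses to a simpler model is due to Colliander, Keel, Staffilani, Takaoka and Tao \cite{ckstt}, who used it to transfer energy to high frequencies; see also \cite{gk}. Their combinatorial model, which is also built from products of planar rectangles, is the closest ancestor of our cube. Giuliani, Guardia, Mart\'in and Pasquali \cite{ggmp} found horseshoes in resonant models for wave, beam and Hartree equations on $\T^2$. Each of these works realises particular models, and we are not aware of an earlier result realising arbitrary ones.

Hani, Pausader, Tzvetkov and Visciglia \cite{hptv} proved that \eqref{res} describes the asymptotics of small localised solutions of \eqref{nls} on $\R\times\T^d$ for $d\le4$, and constructed the corresponding wave operators. Theorem \ref{main}(ii) shows that these asymptotics cannot be classified more easily than finite-dimensional flows in general. For finitely many modes the wave operator is elementary, and we include a direct construction in the manner of \cite{ozawa,ls}.
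\end{remark}

\section{A cube of frequencies}\label{cube-sec}

Let $K\ge1$ and $Q\coloneqq\F_2^{2K}$. We write the elements of $Q$ as $q=(q_1,q_1',\dots,q_K,q_K')$, and its standard basis as $e_1,e_1',\dots,e_K,e_K'$. A coset of the span of $e_r$ and $e_r'$ will be called an \emph{$r$-face}. We place $Q$ in $\Z^d$ so that these faces are rectangles and there are no other right angles.

\begin{lemma}[Placing the cube]\label{cube}
For $d\in\{2,4\}$ there is a map $k\colon Q\to\Z^d$, with $|k(q)|$ constant if $d=4$, that has the following properties.
\begin{itemize}
\item[(a)] One has $k(q+e_r)-k(q+e_r+e_r')+k(q+e_r')=k(q)$ for all $q$ and $r$.
\item[(b)] If $q^1,q^2,q^3\in Q$ and $q^1,q^3\ne q^2$, then
\begin{equation}\label{inner}
(k(q^1)-k(q^2))\cdot(k(q^3)-k(q^2))
\end{equation}
vanishes if and only if $\{q^1,q^3\}=\{q^2+e_r,q^2+e_r'\}$ for some $r$.
\end{itemize}
\end{lemma}

Taking $q^1=q^3$ in (b) shows that $k$ is injective.

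\begin{proof}
First let $d=2$, and identify $\Z^2$ with $\Z[i]$. For $p_1,\dots,p_K\in\Z[i]$ to be chosen, set
$$ \gamma_r(q)\coloneqq\bigl((-1)^{q_r}+i(r+1)(-1)^{q_r'}\bigr)p_r,\qquad k(q)\coloneqq\sum_{r=1}^K\gamma_r(q).$$
Along an $r$-face only $\gamma_r$ changes, and it runs over the vertices of a rectangle. This gives (a) and the ``if'' part of (b).

For the converse, write
$$ k(q^1)-k(q^2)=2\sum_r\alpha_rp_r,\qquad k(q^3)-k(q^2)=2\sum_r\beta_rp_r,$$
where $\alpha_r=a_r+i(r+1)a_r'$ and $\beta_r=b_r+i(r+1)b_r'$. The numbers $a_r,a_r'\in\{-1,0,1\}$ are non-zero exactly at the coordinates in which $q^1$ differs from $q^2$, and similarly for $b_r,b_r'$ and $q^3$. In particular the vectors $\alpha,\beta\in\C^K$ are non-zero.

The quantity \eqref{inner} equals $4\Re\sum_{r,r'}\alpha_r\overline{\beta_{r'}}p_r\overline{p_{r'}}$, which is a Hermitian form in $p$. Suppose that this form vanishes identically. Then $\alpha\beta^*+\beta\alpha^*=0$. Applying this matrix to $\alpha$ shows that $\beta$ is a multiple of $\alpha$, and substituting back shows that $\beta=i\lambda\alpha$ with $\lambda$ real and non-zero. Thus
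$$ b_r=-\lambda(r+1)a_r',\qquad(r+1)b_r'=\lambda a_r\qquad(1\le r\le K).$$
If $a_r\ne0$ this forces $|\lambda|=r+1$, and if $a_r'\ne0$ it forces $|\lambda|=1/(r+1)$. These $2K$ values are distinct, so exactly one of the numbers $a_r,a_r'$ is non-zero. The displayed equations then give $\{q^1,q^3\}=\{q^2+e_r,q^2+e_r'\}$.

For every other triple, \eqref{inner} is therefore a non-zero polynomial in the real and imaginary parts of $p$. We choose $p\in\Z[i]^K$ outside the zero sets of these finitely many polynomials.

Now let $d=4$. Identify $\R^4$ with the quaternions, and the plane used above with the span of the imaginary units $\mathbf i,\mathbf j$. For a large integer $L$, define
$$ \tilde k(q)\coloneqq(L+\gamma_1(q))(L+\gamma_2(q))\cdots(L+\gamma_K(q))\in\Z^4.$$
The modulus of each factor is independent of $q$, so the same is true of $|\tilde k(q)|$. Along an $r$-face only the $r^{\mathrm{th}}$ factor changes, and it runs over a rectangle. Left and right multiplication by non-zero quaternions are similarities, so (a) and the ``if'' part of (b) hold for $\tilde k$. Finally,
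$$\tilde k(q)=L^K+L^{K-1}k(q)+O(L^{K-2}),$$
so the inner product \eqref{inner} for $\tilde k$ is $L^{2K-2}$ times that for $k$, up to an error $O(L^{2K-3})$. The ``only if'' part follows when $L$ is large enough.
\end{proof}

From now on we identify $Q$ with its image in $\Z^d$. Suppose that $a$ is supported on $Q$. By Lemma \ref{cube}, a non-zero term in \eqref{N-def} has $k_1=k_2$, or has $k_3=k_2$, or comes from an $r$-face, which contributes in two orders. Hence $\NN(a)$ is also supported on $Q$, and
\begin{equation}\label{on-cube}
\NN(a)_q=\bigl(2\|a\|_{\ell^2}^2-|a_q|^2\bigr)a_q+2\sum_{r=1}^Ka_{q+e_r}\overline{a_{q+e_r+e_r'}}\,a_{q+e_r'}.
\end{equation}

\section{Programming the cube}\label{program-sec}

We now prove Theorem \ref{quartic} by restricting \eqref{on-cube} to successively smaller invariant subspaces. The first step produces arbitrary coefficients on the parallelograms of a vector space over $\F_2$.

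\begin{lemma}[Storing coefficients in signs]\label{signs}
Let $A$ be a finite vector space over $\F_2$. Let $c(v;g,h)$ be integers, indexed by $v,g,h\in A$, such that
\begin{equation}\label{c-sym}
c(v+g;g,h)=c(v+h;g,h)=c(v;g,h).
\end{equation}
Then there are $K\ge1$, a surjective linear map $\Lambda\colon Q\to A$ and signs $\sigma\colon Q\to\{-1,+1\}$ with the following property. If $b\colon A\to\C$ and $a_q\coloneqq\sigma(q)b_{\Lambda q}$, then for every $q\in Q$, writing $v=\Lambda q$, one has
$$ \sum_{r=1}^Ka_{q+e_r}\overline{a_{q+e_r+e_r'}}\,a_{q+e_r'}=\sigma(q)\,|A|\sum_{g,h\in A}c(v;g,h)\,b_{v+g}\overline{b_{v+g+h}}\,b_{v+h}.$$
\end{lemma}

\begin{proof}
Fix $g,h$. By Fourier inversion on $A$, the function $v\mapsto|A|c(v;g,h)$ is an integer combination of characters. By \eqref{c-sym}, only characters that are trivial on $g$ and $h$ occur. It is therefore a finite sum, with repetitions, of functions $(-1)^{f(v)}$, where $f\colon A\to\F_2$ is affine and is invariant under translation by $g$ and by $h$.

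Make a list of all the triples $(g,h,f)$ that arise, with multiplicity. For each $g\in A$, add to the list the two triples $(g,0,0)$ and $(g,0,1)$, whose contributions cancel. Denote the resulting list by $(g_r,h_r,f_r)_{r=1}^K$. Then
\begin{equation}\label{list}
\sum_{r:\,(g_r,h_r)=(g,h)}(-1)^{f_r(v)}=|A|\,c(v;g,h).
\end{equation}
Define $\Lambda e_r\coloneqq g_r$ and $\Lambda e_r'\coloneqq h_r$; the added triples make $\Lambda$ surjective. Define
$$ \sigma(q)\coloneqq(-1)^{\Theta(q)},\qquad\Theta(q)\coloneqq\sum_{j=1}^Kq_jq_j'f_j(\Lambda q)\in\F_2.$$

We sum $\Theta$ over the $r$-face through $q$. For $j\ne r$, the product $q_jq_j'$ is constant on the face and $f_j\circ\Lambda$ is affine, so the $j^{\mathrm{th}}$ term sums to zero. For $j=r$, the function $f_r\circ\Lambda$ is constant on the face and $q_rq_r'$ sums to one. Hence
$$ \sigma(q+e_r)\,\sigma(q+e_r+e_r')\,\sigma(q+e_r')=\sigma(q)(-1)^{f_r(v)}.$$
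The $r^{\mathrm{th}}$ term on the left-hand side of the lemma is thus
$$\sigma(q)(-1)^{f_r(v)}b_{v+g_r}\overline{b_{v+g_r+h_r}}\,b_{v+h_r},$$
and the claim follows from \eqref{list}.
\end{proof}

So far four variables can interact only if their indices form a parallelogram. We remove this constraint by colouring $A$ with a quadratic function.

\begin{lemma}[Arbitrary real interactions]\label{colour}
Let $\F$ be a finite field of characteristic two. There is a positive integer $D$, depending only on $\F$, with the following property. Let $m\colon\F^4\to\Z$ obey
\begin{equation}\label{m-sym}
m(j_1,j_2,j_3,j_4)=m(j_2,j_1,j_4,j_3)=m(j_4,j_3,j_2,j_1),
\end{equation}
and for $w\in\C^\F$ define
$$ F_m(w)_j\coloneqq\sum_{j_1,j_2,j_3\in\F}m(j_1,j_2,j_3,j)\,w_{j_1}\overline{w_{j_2}}w_{j_3}.$$
Then there are $K\ge1$ and a linear map $T_0\colon\C^\F\to\C^Q$ such that
\begin{equation}\label{T0}
\NN(T_0w)=2\|T_0w\|_{\ell^2}^2\,T_0w+T_0\bigl(DF_m(w)-(|w_j|^2w_j)_{j\in\F}\bigr).
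\end{equation}
Each coordinate of $T_0w$ is of the form $\pm w_j$, and each $j$ occurs equally often.
\end{lemma}

\begin{proof}
Take $A\coloneqq\F^3$, with the colouring $\kappa(v)\coloneqq v_3+v_1v_2$. In characteristic two,
\begin{equation}\label{second}
\kappa(v+g)+\kappa(v+g+h)+\kappa(v+h)+\kappa(v)=g_1h_2+g_2h_1.
\end{equation}
For $j\in\F$, let $\nu(j)>0$ be the number of $(g_1,g_2,h_1,h_2)\in\F^4$ with $g_1h_2+g_2h_1=j$. Let $L\coloneqq\prod_j\nu(j)$. Given $v,g,h\in A$, write
\begin{equation}\label{colours}
(j_1,j_2,j_3,j_4)=(\kappa(v+g),\kappa(v+g+h),\kappa(v+h),\kappa(v))
\end{equation}
and set
$$ c(v;g,h)\coloneqq\frac{L\,m(j_1,j_2,j_3,j_4)}{\nu(j_1+j_2+j_3+j_4)}\in\Z.$$
Replacing $v$ by $v+g$ reverses the tuple \eqref{colours}, and replacing $v$ by $v+h$ changes it to $(j_2,j_1,j_4,j_3)$. Hence \eqref{m-sym} implies \eqref{c-sym}.

Fix $v$ and $j_1,j_2,j_3$, and let $j_4=\kappa(v)$. For each choice of $g_1,g_2,h_1,h_2$, there is exactly one $g_3$ with $\kappa(v+g)=j_1$, and exactly one $h_3$ with $\kappa(v+h)=j_3$. By \eqref{second}, the number of pairs $(g,h)$ obeying \eqref{colours} is therefore $\nu(j_1+j_2+j_3+j_4)$. For $b_v\coloneqq w_{\kappa(v)}$ we conclude that
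$$ \sum_{g,h}c(v;g,h)\,b_{v+g}\overline{b_{v+g+h}}\,b_{v+h}=L\,F_m(w)_{\kappa(v)}.$$
Let $\Lambda,\sigma$ be given by Lemma \ref{signs}, and set $(T_0w)_q\coloneqq\sigma(q)w_{\kappa(\Lambda q)}$. Then \eqref{on-cube} gives \eqref{T0} with $D\coloneqq2|A|L$. Each $j$ occurs equally often, because $\Lambda$ is surjective and all colour classes have the same size.
\end{proof}

Two defects remain: the coefficients $m$ are real, and \eqref{T0} contains the term $|w_j|^2w_j$. The latter cannot be cancelled directly, since its coefficient is not a multiple of $D$. We cure both by using eight copies of each variable, with suitable phases.

\begin{proof}[Proof of Theorem \ref{quartic}]
Each monomial of $H$ is a product of two sesquilinear forms. Splitting these into real and imaginary parts, we can write $H$ as a finite sum of products $\langle Bz,z\rangle\langle B'z,z\rangle$, where $B,B'$ are Hermitian matrices over $\mathbb Q(i)$. After multiplying $H$ by a positive integer, which only affects $\mu_0$, we may assume that their entries lie in $\Z[i]$. Then
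$$ \partial_{\bar z_j}H(z)=\sum_{j_1,j_2,j_3}h(j_1,j_2,j_3,j)\,z_{j_1}\overline{z_{j_2}}z_{j_3},$$
where $h(j_1,j_2,j_3,j_4)\in\Z[i]$ is the sum of the expressions $B_{j_2j_1}B'_{j_4j_3}+B'_{j_2j_1}B_{j_4j_3}$. Each of the two permutations in \eqref{m-sym} replaces $h$ by its complex conjugate.

Choose a finite field $\F$ of characteristic two with at least $8n$ elements, and regard
$$ I\coloneqq\{1,\dots,n\}\times(\Z/4\Z)\times\{1,2\}$$
as a subset of $\F$. Let $D$ be the integer from Lemma \ref{colour}. We define two tensors $m',m''$ on $\F^4$, both vanishing outside $I^4$. On a quadruple of indices $(j_a,l_a,t_a)\in I$, $a=1,2,3,4$, they are given by
\begin{align*}
m'&\coloneqq1_{t_1=t_2=t_3=t_4}\,\Re\bigl(h(j_1,j_2,j_3,j_4)\,i^{-l_1+l_2-l_3+l_4}\bigr),\\
m''&\coloneqq1_{(j_1,l_1)=\dots=(j_4,l_4)}\,\bigl(\delta_{t_1t_2}J_{t_3t_4}+J_{t_1t_2}\delta_{t_3t_4}-2DJ_{t_1t_2}J_{t_3t_4}\bigr),
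\end{align*}
where $J\coloneqq\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$. Both are integer-valued and obey \eqref{m-sym}.

Let $\alpha$ be a complex number with $|\alpha|=1$ and $\Re\alpha=\frac1{2D}$. For $z\in\C^n$, define $w=Ez\in\C^\F$ by
$$ w_{(j,l,1)}\coloneqq i^lz_j,\qquad w_{(j,l,2)}\coloneqq\alpha i^lz_j,$$
with $w=0$ outside $I$. We compute $F_{m'}(w)$ and $F_{m''}(w)$, which also vanish outside $I$.

For fixed $l_4$, the quantity $l_1-l_2+l_3-l_4$ takes each value in $\Z/4\Z$ sixteen times. Also $\sum_{l\in\Z/4\Z}\Re(hi^{-l})i^l=2h$ for every complex number $h$. Since $|\alpha|=1$, it follows that
$$ F_{m'}(Ez)=32\,E\,\partial_{\bar z}H(z).$$

The map $F_{m''}$ acts separately on each pair $W=(w_{(j,l,1)},w_{(j,l,2)})$, by the formula
$$ W\mapsto(|W|^2-2DX)JW+XW,\qquad X\coloneqq2\Re(W_1\overline{W_2}).$$
For $w=Ez$ we have $|W|^2=2|z_j|^2$ and $X=|z_j|^2/D$. The coefficient of $JW$ therefore vanishes, and $DF_{m''}(w)=(|w_\iota|^2w_\iota)_{\iota\in\F}$.

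Now apply Lemma \ref{colour} with $m=m'+m''$. The contribution of $m''$ cancels the last term of \eqref{T0}, and we obtain \eqref{intertwine} with $T\coloneqq T_0E$ and $\mu_0=32D$. The remaining assertions follow from the form of $E$ and $T_0$, and from Lemma \ref{cube}.
\end{proof}

\section{Proof of main theorem}\label{proof-sec}

We first convert a polynomial flow into a quartic Hamiltonian system. Raising the dimension to lower the degree is a standard device, used in a similar way in \cite{torres}.

\begin{proposition}[Polynomial flows inside the resonant system]\label{flows}
Let $(N,Y)$ be a polynomial flow in $\R^n$, and let $d\in\{2,4\}$. There are constants $\lambda,\mu_0>0$ and a polynomial embedding $\Psi$ of $N$ into the functions on a finite subset of $\Z^d$, lying on a centred sphere if $d=4$, such that
\begin{equation}\label{a-def}
a(\tau)\coloneqq e^{-i\lambda\tau}\Psi(y(\mu_0\tau))
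\end{equation}
solves \eqref{res} for every $y\in N$. Furthermore there are frequencies $\ell_1,\dots,\ell_n$ with $|\Psi(y)_{\ell_j}|=y_j$ on $N$.
\end{proposition}

\begin{proof}
Let $N$ lie on the sphere of radius $R$. Then $Y(y)\cdot y=0$ on $N$, and so $Y(y)=S(y)y$ on $N$, where
$$S(y)\coloneqq R^{-2}\bigl(Y(y)y^T-yY(y)^T\bigr)$$
is skew-symmetric. Let $b$ be the vector listing the real coefficients of the polynomial entries of $S$, and put $\eta\coloneqq(1,y,b)$. Along a trajectory we have $\partial_\tau\eta=\hat S(\eta)\eta$, where $\hat S$ is $S$ padded with zeroes. We may regard $\hat S$ as a skew-symmetric matrix of polynomials in $\eta$ with \emph{integer} coefficients, of degree at most $p$ say, where $p\ge1$.

Let $\xi=\xi(y)\coloneqq\eta^{\otimes p}$. Every monomial of degree at most $p$ in $(y,b)$ is a coordinate of $\xi$. In particular the $y_j$ are coordinates, and one coordinate, which we call $\xi_0$, equals $1$. The norm $|\xi|=|\eta|^p$ is constant on $N$. By the Leibniz rule,
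$$ \partial_\tau\xi=\sum_\beta\xi_\beta S_\beta\xi$$
for certain constant skew-symmetric integer matrices $S_\beta$, where $\beta$ runs over the coordinates of $\xi$.

Consider the rational quartic Hamiltonian
$$ H(z)\coloneqq\sum_\beta\Re(z_\beta\overline{z_0})\,\langle iS_\beta z,z\rangle.$$
At a real point $\xi$ the factors $\langle iS_\beta\xi,\xi\rangle$ vanish, and hence
$$\partial_{\bar z}H(\xi)=i\xi_0\sum_\beta\xi_\beta S_\beta\xi=i\partial_\tau\xi.$$
So $\xi$ solves the equation of motion of $H$. Apply Theorem \ref{quartic}, and take $\Psi(y)\coloneqq T\xi(y)$ and $\lambda\coloneqq2\|T\xi\|_{\ell^2}^2$, which is constant on $N$. For $\ell_j$ take any frequency at which $T\xi$ is a unimodular multiple of the coordinate $y_j>0$.
\end{proof}

It remains to pass from \eqref{res} to the two equations. In the rest of this section, implied constants may depend on the flow, on $s$ and on the number of derivatives taken, but not on $\eps$, $t$ or $y$. Note that all $\tau$-derivatives of \eqref{a-def} are bounded, uniformly in $\tau\in\R$ and $y\in N$.

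\subsection{Two-scale profiles}

Write each equation on $\T^d$ as $\LL u=G(u)$, and introduce an operator $\mathcal M$, as follows:
\begin{align*}
\LL&=\partial_t^2-\Delta+1,&G(u)&=-u^3,&\mathcal M&=2\partial_t&&\text{for \eqref{kg}};\\
\LL&=i\partial_t+\Delta,&G(u)&=|u|^2u,&\mathcal M&=i&&\text{for \eqref{nls}}.
\end{align*}
We claim that there are functions $U_1(\tau,t,x)$ and $U_3(\tau,t,x)$, real-valued in the case of \eqref{kg}, such that
\begin{equation}\label{profile}
\LL U_1=0,\qquad\mathcal M\partial_\tau U_1+\LL U_3=G(U_1),
\end{equation}
where $\LL$ acts in $(t,x)$. Each of them is a combination of a fixed finite set of exponentials $e^{i(k\cdot x-\Omega t)}$, with coefficients that are bounded together with all their $\tau$-derivatives. The key identity is that, for $k=k_1-k_2+k_3$,
\begin{equation}\label{phase}
|k|^2-|k_1|^2+|k_2|^2-|k_3|^2=2(k_1-k_2)\cdot(k_3-k_2).
\end{equation}

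For \eqref{nls}, take
$$ U_1\coloneqq\sum_ka_k(\tau)e^{i(k\cdot x-|k|^2t)},\qquad\mu\coloneqq\mu_0.$$
By \eqref{phase}, the terms of $G(U_1)$ that are annihilated by $\LL$ are exactly those appearing in \eqref{N-def}. By \eqref{res} they sum to $i\partial_\tau U_1$. On each remaining term the symbol of $\LL$ is non-zero, and we divide by it to obtain $U_3$.

For \eqref{kg}, all frequencies in the support of $a$ have the same length $R$. Put $\omega\coloneqq\langle R\rangle$ and
$$ \psi(\tau,x)\coloneqq\sum_ka_k\Bigl(\frac{3\tau}{8\omega}\Bigr)e^{ik\cdot x},\qquad U_1\coloneqq\Re(e^{-i\omega t}\psi),\qquad\mu\coloneqq\frac{3\mu_0}{8\omega}.$$
Then
$$ G(U_1)=-\tfrac34\Re(e^{-i\omega t}|\psi|^2\psi)-\tfrac14\Re(e^{-3i\omega t}\psi^3).$$
The frequencies of $\psi^3$ obey $1+|k|^2\le1+9R^2<9\omega^2$, so the symbol of $\LL$ does not vanish on any term of the second expression. In the first expression it vanishes only on the terms with $|k|=R$. By \eqref{phase} these sum to $-\frac34\Re(e^{-i\omega t}\sum_k\NN(a)_ke^{ik\cdot x})$, which equals $2\partial_t\partial_\tau U_1$ by \eqref{res}. We again obtain $U_3$ by division.

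In both cases, if $\tau$ is frozen, then $U_1$ is a linear solution whose amplitude at $\ell_j$ is $y_j(\mu\tau)$. We let $\Phi(y)$ be the state of this linear solution at $\tau=t=0$.

We will use two standard estimates, valid on both the torus and the waveguide. First, the linear flow is an isometry of $X^s$ (with its usual Hilbert norm), so in Duhamel's formula a forcing term is controlled by its $L^1_tH^s$ norm. Second, $H^s$ is an algebra that embeds in $L^\infty$, and so
\begin{equation}\label{lip}
\|G(f+w)-G(f+w')\|_{H^s}\lesssim\bigl(\|f\|_{C^s}+\|w\|_{H^s}+\|w'\|_{H^s}\bigr)^2\|w-w'\|_{H^s}.
\end{equation}
In particular, solutions are unique and persist as long as their $X^s$ norm stays bounded. We also have $H^{s-1}\subset L^\infty$, so the $X^s$ norm controls the amplitudes.

\subsection{The torus}

Define
\begin{equation}\label{uapp}
u_{\mathrm{app}}(t,x)\coloneqq\eps U_1(\eps^2t,t,x)+\eps^3U_3(\eps^2t,t,x).
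\end{equation}
By \eqref{profile}, we have $\LL u_{\mathrm{app}}-G(u_{\mathrm{app}})=O(\eps^5)$ in $C^s$, uniformly in $t$. Let $u$ be as in Theorem \ref{main}(i), and set $w\coloneqq u-u_{\mathrm{app}}$. Then $\|w[0]\|_{X^s}\lesssim\eps^3$. For as long as $\|w\|_{X^s}\le\eps^2$, Duhamel's formula and \eqref{lip} give
$$ \|w[t]\|_{X^s}\lesssim\eps^3+\int_0^t\bigl(\eps^2\|w[t']\|_{X^s}+\eps^5\bigr)\,dt'.$$
Gronwall's inequality then yields $\|w[t]\|_{X^s}\lesssim\eps^3e^{O(\eps^2t)}$. If $c$ is small, this is $O(\eps^{5/2})$ for $t\le t_\eps$. By continuity, $u$ exists up to time $t_\eps$ and $\|w[t]\|_{X^s}\le\eps^2$ there, provided $\eps_0$ is small. Since the amplitude of $u_{\mathrm{app}}$ at $\ell_j$ is $\eps y_j(\mu\eps^2t)+O(\eps^3)$, this proves (i).

\subsection{The waveguide}

We change variables from $(t,x_0,u)$ to $(\rho,\eta,v)$ by setting
\begin{align*}
t&=\rho\cosh\eta,&x_0&=\rho\sinh\eta,&u&=\rho^{-1/2}v&&\text{for \eqref{kg}};\\
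t&=\rho,&x_0&=\rho\eta,&u&=\rho^{-1/2}e^{ix_0^2/4t}v&&\text{for \eqref{nls}}.
\end{align*}
A direct computation transforms the equation into
\begin{equation}\label{v-eq}
\LL v+\rho^{-2}\mathcal Ev=\rho^{-1}G(v).
\end{equation}
Here $\LL$ acts in the variables $(\rho,x)$, and $\mathcal E$ is $\frac14-\partial_\eta^2$ for \eqref{kg} and $\partial_\eta^2$ for \eqref{nls}.

Fix a real function $\chi\in C_c^\infty((-1,1))$ with $\chi(0)=1$. With $\tau\coloneqq\eps^2\chi(\eta)^2\log\rho$, set
$$ v_{\mathrm{app}}\coloneqq\eps\chi(\eta)\,U_1(\tau,\rho,x)+\eps^3\chi(\eta)^3\rho^{-1}U_3(\tau,\rho,x).$$
When we insert this into \eqref{v-eq}, the terms of order $\rho^{-1}$ are $\eps^3\chi^3\rho^{-1}$ times
$$\mathcal M\partial_\tau U_1+\LL U_3-G(U_1),$$
which vanishes by \eqref{profile}. Each $\eta$-derivative costs at most a factor $1+|\log\rho|$. The remaining error in \eqref{v-eq}, together with any fixed number of its derivatives, is therefore $O(\eps\rho^{-2}(1+|\log\rho|)^{O(1)})$.

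Let $u_{\mathrm{app}}$ now denote the corresponding function of $(t,x_0,x)$ for $t\ge1$, extended by zero outside the region $|\eta|<1$. Let $\mathrm{Err}$ be its error in the original equation. On the support of these functions, $|x_0|\le t$ and $\rho$ is comparable to $t$. The derivatives $\partial_t,\partial_{x_0}$ are combinations of $\partial_\rho$ and $\rho^{-1}\partial_\eta$, with coefficients that are smooth functions of $\eta$. The phase $e^{ix_0^2/4t}$ also has bounded derivatives there. Hence
\begin{equation}\label{app-bounds}
\|u_{\mathrm{app}}(t)\|_{C^s}\lesssim\eps t^{-1/2},\qquad\|u_{\mathrm{app}}[t]\|_{X^s}\lesssim\eps,\qquad\|\mathrm{Err}(t)\|_{H^s}\lesssim\eps t^{-7/4}.
\end{equation}

We seek $u_y=u_{\mathrm{app}}+w$, with $w$ in the complete metric space
$$ \mathcal B\coloneqq\Bigl\{w\in C([1,\infty);X^s):\ \sup_{t\ge1}t^{3/4}\|w[t]\|_{X^s}\le C_1\eps\Bigr\}.$$
For $w\in\mathcal B$, let $\Gamma_yw$ be the solution of the linear equation on the waveguide with forcing term
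$$G(u_{\mathrm{app}}+w)-G(u_{\mathrm{app}})-\mathrm{Err}$$
that tends to zero as $t\to\infty$. It is given by Duhamel's formula on $[t,\infty)$. By \eqref{lip} and \eqref{app-bounds}, we have $\|\Gamma_y0[t]\|_{X^s}\lesssim\eps t^{-3/4}$, and for $w,w'\in\mathcal B$,
\begin{equation}\label{contract}
\|(\Gamma_yw-\Gamma_yw')[t]\|_{X^s}\lesssim(1+C_1)^2\eps^2\int_t^\infty\|(w-w')[t']\|_{X^s}\,\frac{dt'}{t'}.
\end{equation}
If we choose $C_1$ large and then $\eps_0$ small, $\Gamma_y$ is a contraction on $\mathcal B$. Its fixed point $w_y$ gives a solution $u_y$ with $\|u_y[t]\|_{X^s}\lesssim\eps$.

On the slice $x_0=0$ we have $\eta=0$, $\rho=t$ and $\partial_t=\partial_\rho$. The amplitude of $u_{\mathrm{app}}$ at $\ell_j$ is therefore $\eps t^{-1/2}y_j(\mu\eps^2\log t)+O(\eps t^{-3/2})$. The correction $w_y$ changes this by $O(\eps t^{-3/4})$, which gives the estimate in (ii).

It remains to show that $y\mapsto u_y[1]$ is continuous and injective. By \eqref{contract}, the maps $\Gamma_y$ also contract $\mathcal B$ by a factor $\frac12$ in the weaker norm $\|w\|_*\coloneqq\sup_tt^{1/2}\|w[t]\|_{X^s}$, if $\eps_0$ is small. Thus
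$$\|w_{y'}-w_y\|_*\le2\|\Gamma_{y'}w_y-\Gamma_yw_y\|_*.$$
The two forcing terms on the right are $O(t^{-7/4})$ in $H^s$, and their difference tends to zero for each $t$ as $y'\to y$. Continuity follows by dominated convergence.

If $u_y[1]=u_{y'}[1]$, then the two solutions coincide, so the trajectories of $y$ and $y'$ at time $\mu\eps^2\log t$ are within $O(t^{-1/4})$ of each other. By Gronwall's inequality, their distance is at least $|y-y'|t^{-O(\eps^2)}$. For small $\eps_0$ this forces $y=y'$. This completes the proof of Theorem \ref{main}.

\subsection{The three-dimensional torus}

For finite times one can lower the dimension in \eqref{kg} to three, at the price of a carrier frequency that depends on $\eps$.

\begin{proposition}\label{three}
Let $(N,Y)$ be a polynomial flow, and let $\ell_j\in\Z^2$ and $\mu$ be given by Theorem \ref{main} for \eqref{nls}. There is $c>0$ with the following property. For all small $\eps$, all integers $M\ge\eps^{-2}$ and all $y\in N$, there is a solution of \eqref{kg} on $\T^3$, with trigonometric polynomial data, such that
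$$ \Amp_{(\ell_j,M)}(2\langle M\rangle t')=\tfrac2{\sqrt3}\,\eps\,y_j(\mu\eps^2t')+O(\eps^2)\qquad\bigl(0\le t'\le c\eps^{-2}\log(1/\eps)\bigr).$$
\end{proposition}

\begin{proof}
Write $t'\coloneqq t/(2\langle M\rangle)$, $x'\coloneqq(x_1,x_2)$ and $\theta\coloneqq Mx_3-\langle M\rangle t$. For a function $\varphi(t',x')$ and an integer $l$,
$$ (\partial_t^2-\Delta+1)(e^{il\theta}\varphi)=e^{il\theta}\Bigl(1-l^2-il\partial_{t'}-\Delta_{x'}+\frac{\partial_{t'}^2}{4\langle M\rangle^2}\Bigr)\varphi.$$
All errors below are measured in the Wiener algebra, whose norm is the $\ell^1$ norm of the Fourier coefficients. Let $\varphi_1$ be $2/\sqrt3$ times the function \eqref{uapp} for \eqref{nls}, so that
$$(i\partial_{t'}+\Delta_{x'})\varphi_1=\tfrac34|\varphi_1|^2\varphi_1+O(\eps^5).$$
Up to $O(\eps^5)$, the function $\varphi_1^3$ is a finite sum of exponentials $e^{i(k\cdot x'-\Omega t')}$ with coefficients of size $O(\eps^3)$ that depend on $\eps^2t'$. Here $k=k_1+k_2+k_3$ and $\Omega=|k_1|^2+|k_2|^2+|k_3|^2$. On such an exponential, the operator $-8-3i\partial_{t'}-\Delta_{x'}$ has symbol $-8-3\Omega+|k|^2\le-8$. Dividing by this symbol, we find $\varphi_3=O(\eps^3)$ which this operator maps to $-\frac14\varphi_1^3+O(\eps^5)$. Then $\Re(e^{i\theta}\varphi_1+e^{3i\theta}\varphi_3)$ solves \eqref{kg} with error $O(\eps^5+\eps M^{-2})=O(\eps^5)$.

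Let $u$ be the solution with the same initial state, and let $w$ be the difference of the two functions. Use the norm $\sum_k(|\hat w|^2+\langle k\rangle^{-2}|\partial_t\hat w|^2)^{1/2}$, which is preserved by the linear flow. Every frequency that occurs has $k_3$ an odd multiple of $M$, so Duhamel's formula gains a factor $1/M$, which converts $dt$ into $O(dt')$. The Gronwall argument used for Theorem \ref{main}(i) now applies in the variable $t'$, and gives $w=O(\eps^2)$ on the stated interval. The claim follows by reading off the amplitudes of $\Re(e^{i\theta}\varphi_1)$.
\end{proof}

\section{Encoding a Turing machine}\label{turing-sec}

To prove Theorem \ref{turing} we need a polynomial flow which signals halting with a uniform margin. Step-by-step simulations of Turing machines by polynomial ODE were given in \cite{gcb} and compactified in \cite{cmp}. For our purpose it is quicker to use Diophantine equations, together with a device that goes back to Richardson \cite{richardson}; see also \cite[Chapter 9]{mat}.

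\begin{lemma}[A polynomial flow that detects halting]\label{halting}
There are a polynomial flow $(N,Y)$, an index $j$, and explicit points $y^m\in N$ with rational coordinates, such that $y^m_j(\tau)\le\frac65$ for all $\tau\ge0$ when $m\notin\mathtt{HALT}$, and $\limsup_{\tau\to\infty}y^m_j(\tau)=3$ when $m\in\mathtt{HALT}$.
\end{lemma}

\begin{proof}
The set $\mathtt{HALT}$ is recursively enumerable. By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{mat}, there is an integer polynomial $P(m,x_1,\dots,x_l)$ such that $m\in\mathtt{HALT}$ if and only if $P(m,\cdot)$ has a zero in $\Z^l$. Choose an integer polynomial $W(m,x)$ such that
$$ W(m,x)\ge3\bigl(1+|\nabla_xP(m,x')|^2\bigr)\quad\text{whenever }\max_i|x_i-x_i'|\le\tfrac12.$$
A large multiple of a large power of $1+m^2+|x|^2$ will do. For $r\ge0$, set
$$ x_i(r)\coloneqq r\sin(r^{2i-1}),\qquad F(r)\coloneqq W(m,x(r))\Bigl(P(m,x(r))^2+\sum_{i=1}^l\sin^2\pi x_i(r)\Bigr).$$

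Suppose that $m\notin\mathtt{HALT}$, and let $n\in\Z^l$ be a nearest lattice point to $x=x(r)$. Then $|x-n|^2\le\sum_i\sin^2\pi x_i$. The mean value theorem and the Cauchy--Schwarz inequality give
$$ 1\le P(m,n)^2\le\tfrac13W(m,x)\bigl(P(m,x)^2+|x-n|^2\bigr)\le\tfrac13F(r).$$
So $F\ge3$ everywhere.

Suppose instead that $P(m,n)=0$ for some $n\in\Z^l$. For large $R$ we construct nested intervals $I_0\supset I_1\supset\dots\supset I_l$, with $|I_i|=R^{1/2-2i}$ and $I_0=[R,R+R^{1/2}]$. On $I_{i-1}$ the phase $r^{2i-1}$ increases by at least $R^{1/2}$, so $x_i$ takes the value $n_i$ somewhere in $I_{i-1}$. Let $I_i$ be a subinterval of the required length containing such a point. Since $\partial_rx_i=O(R^{2i-1})$, we have $x_i=n_i+O(R^{-1/2})$ on $I_i$. Hence $x(r)=n+O(R^{-1/2})$ on $I_l$, and $\liminf_{r\to\infty}F(r)=0$.

Now let $\zeta(r)\in\R^{4l+2}$ be the vector with coordinates $r$, $m$, and the sines and cosines of $r^{2i-1}$ and of $\pi x_i(r)$ for $1\le i\le l$. It solves an autonomous polynomial ODE $\partial_r\zeta=Z(\zeta)$, whose coefficients lie in $\Z[\pi]$ and do not depend on $m$. Both $F$ and $\partial_rF$ are polynomials in $\zeta$, and $\zeta(0)$ and $F(0)$ have integer entries.

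Consider the curve $(\Sigma(\zeta),\Sigma(F))$ in $S^{4l+2}\times S^1$, parametrised by the new time $\tau$ defined by $\tau(0)=0$ and
$$ \frac{d\tau}{dr}=\Bigl(\frac{1+|\zeta|^2}2\Bigr)^p.$$
The map $r\mapsto\tau$ is a bijection of $[0,\infty)$. If $p$ is large, then as in \eqref{stereo} this curve is a trajectory of a polynomial vector field tangent to $S^{4l+2}\times S^1$. The field does not depend on $m$, and the initial point is rational. Applying \eqref{positive}, we obtain a polynomial flow in which one of the coordinates is
$$ 2-\frac{F^2-1}{F^2+1}=1+\frac2{1+F^2}.$$
This coordinate has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{turing}]
Apply Theorem \ref{main} to the flow in Lemma \ref{halting}, and let $\ell\coloneqq\ell_j$. Choose $\eps_1\le\eps_0$ and $t_1\ge1$ with $C\eps_1\le\frac12$ and $Ct_1^{-1/4}\le\frac12$. In (b), (c) and (d), the normalised amplitude is then within $\frac12$ of $y^m_j(\tau)$, where $\tau$ is $\mu\eps^2t$ on the torus and $\mu\eps_1^2\log t$ on the waveguide.

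If $m\notin\mathtt{HALT}$, the normalised amplitude never exceeds $\frac65+\frac12<2$, so (b), (c) and (d) all fail. If $m\in\mathtt{HALT}$, then $y^m_j(\tau)>\frac52$ at arbitrarily large times $\tau$, which gives (d). Any one such time lies below $\mu\eps^2t_\eps=\mu c\log(1/\eps)$ once $\eps$ is small enough, which gives (c), and hence (b).
\end{proof}

\end{document}
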